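\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defn*}{Definition}

\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmax}{p_{\max}}

\begin{document}

\title{The Exact Threshold for 1-Independent Percolation in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the critical threshold for 1-independent bond percolation on $\Z^d$ is exactly $4-2\sqrt3$ in every sufficiently high dimension, which proves a conjecture of Falgas-Ravry and Pfenninger. One step uses the overlapping block method of Ball \cite{Ball}. The main new step is a local theorem: however small the excess over $4-2\sqrt3$, the barrier used in the extremal construction must leak.
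\end{abstract}

\section{Introduction}

A bond percolation model on a graph $H$ is \emph{1-independent} if the states of two sets of edges are independent whenever no vertex is incident with both sets. These models arise naturally in renormalisation, and they underlie the confidence interval method of Balister, Bollob\'as and Walters \cite{BBW}. Following Balister and Bollob\'as \cite{BB}, we write $\pmax(H)$ for the supremum of those $p$ for which some 1-independent model, with every edge open with probability at least $p$, almost surely has no infinite open cluster.

The value of $\pmax$ is known for trees \cite{BB}, but it has not been determined for $\Z^d$ with any $d\geq2$. In the plane the best bounds are $0.555197\ldots\leq\pmax(\Z^2)\leq0.8457$, due to Balister, Johnston, Savery and Scott \cite{BJSS}. In high dimensions the same authors proved that $\lim_{d}\pmax(\Z^d)\leq0.5847$, while Day, Falgas-Ravry and Hancock \cite{DFH} showed that $\pmax(\Z^d)\geq4-2\sqrt3=0.5358\ldots$ for every $d$.

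Falgas-Ravry and Pfenninger \cite{FP} proved that $\pmax(\Z^2\times K_n)\to4-2\sqrt3$, and conjectured that there is a finite $d$ for which $\pmax(\Z^d)$ is \emph{equal} to $4-2\sqrt3$. No asymptotic estimate can settle this. One has to exclude every improvement of the construction in \cite{DFH}, however small, in a fixed dimension, and the planar bound above shows that improvements do exist when $d=2$.

One step of our proof follows \cite{Ball}. To rule out percolation in three dimensions, where planar duality is unavailable, Ball covered space by overlapping blocks, extracted mutually independent blocks from any long path, and counted paths. We use this argument to rule out long lines along which three large clusters meet.

In Section~2 we recall the extremal construction and the earlier method. In Section~3 we describe the large clusters in a block, and in Section~4 we prove the local theorem. We combine these in Section~5 to prove the following, in which $Q_n=\{0,1\}^n$ is the hypercube.

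\begin{thm}\label{main}
There is an $n_0$ such that:
\begin{itemize}
\item $\pmax(\Z^3\times Q_n)=4-2\sqrt3$ for all $n\geq n_0$.
\item $\pmax(\Z^d)=4-2\sqrt3$ for all $d\geq n_0+3$.
\end{itemize}
\end{thm}

Section~6 contains some remarks on lower dimensions.

\section{Walls at density $4-2\sqrt3$}

Put $p_*=4-2\sqrt3$, $\theta(s)=(1+\sqrt{2s-1})/2$, $\theta=\theta(p_*)$ and $\beta=\sqrt{p_*}$. Then $\theta=0.633\ldots$, $\beta=0.732\ldots$, and
\begin{equation}\label{id}
\theta^2+(1-\theta)^2=p_*,\qquad \theta\beta=1-p_*.
\end{equation}
In a product $G\times\{0,1\}$ we write $x^0,x^1$ for the two copies of a vertex $x$. We call $x$ a \emph{column} and $x^0x^1$ its \emph{rung}, and we say that a column is closed if its rung is.

\begin{defn*}
The \emph{wall measure} $\nu$ on $G\times\{0,1\}$ is obtained as follows. Independently, each $x^0$ is red with probability $\theta$ and blue otherwise, and each $x^1$ is blue with probability $\beta$ and uncoloured otherwise. An edge within a layer is open if and only if both ends are red or both are blue. The column $x$ is closed if and only if $x^0$ is red and $x^1$ is blue.
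\end{defn*}

By (\ref{id}) every edge is open with probability $p_*$. Nevertheless no open path joins a red vertex to a blue one, because the only open edge at an uncoloured vertex is its rung. By placing such walls on concentric cubical shells, Day, Falgas-Ravry and Hancock obtained the lower bound that we need.

\begin{lem}[{\cite[Theorem 7]{DFH}}]\label{lower}
$\pmax(\Z^d)\geq p_*$ for every $d\geq2$.
\end{lem}

The method of \cite{FP} for the upper bound is to fix $p>p_*$ and show that, if $n$ is large in terms of $p$, the largest clusters in two adjacent copies of $K_n$ are very likely to be joined. The theorem of \cite{BBW} then gives percolation on $\Z^2\times K_n$.

There are two obstacles to proving Theorem~\ref{main} in this way. First, the hypercube is sparse, and may itself be divided by walls. Second, we must fix $n$ before letting $p\downarrow p_*$. A slight perturbation of $\nu$ shows that the large clusters in adjacent hypercubes can then be very unlikely to be joined. We therefore prove two weaker statements:
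\begin{enumerate}
\item Walls may occur, but three large clusters are very unlikely to meet in one place.
\item If $p>p_*$, then every wall leaks with some positive probability, and these leaks can be treated as independent.
\end{enumerate}
In three dimensions the first statement forces the walls around the origin to have large area, and the second then shows that they can be crossed.

\section{Finding the large clusters in a block}

We work with a 1-independent measure $\Prb$ on $\Z^3\times Q_n$ in which every edge is open with probability exactly $p$, where $p_*\leq p\leq p_*+1/n$. We write $q=1-p$. A \emph{cluster of} a vertex set is a component of the open subgraph that it induces. Distances between laws are in total variation.

\begin{defn*}
The \emph{fibre} over $z\in\Z^3$ is $F_z=\{z\}\times Q_n$. A \emph{block} is the union of the four fibres over a unit square of $\Z^3$.

We fix a deterministic set $T$ of vertices with $|T\cap F_z|\leq n^{-0.9}2^n$ for all $z$. We write $K_z$ for the cluster of $F_z\setminus T$ with more than $2^{n-1}$ vertices, if there is one.
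\end{defn*}

The set $T$ will be reserved for leaks in Section~5. Throughout this section $\eps>0$ and $m\geq1$ are fixed, and asymptotic notation refers to $n\to\infty$, uniformly in $p$, $\Prb$ and $T$. We put $\eta=1/\log n$ and let $M\geq2^{m+1}$ be a sufficiently large constant.

Let $Q$ be a fibre, a union of two adjacent fibres, or a block. Thus $Q$ is a hypercube with $n$ \emph{fibre directions} and at most two others. Let $\cE$ be an event with $\Prb(\cE)\geq\eps$, and let $\chi:Q\to\{1,2,3\}$ be a colouring which is constant on each cluster of $Q\setminus T$. Both may depend arbitrarily on the configuration in $Q$. Our aim is to show that one colour must dominate each fibre, and that the dominant colour can change only across a wall.

\begin{defn*}
Let $J$ be a set of fibre directions. A \emph{part} is a maximal set of vertices of $Q$ which agree outside $J$, and a \emph{slice} is a maximal set which agree on $J$. A vertex $v$ in a part $A$ is a \emph{star} if $v\in T$, or if its cluster in $A\setminus T$ has fewer than $n$ vertices. Its \emph{label} is $\sigma_v=*$ if it is a star, and $\sigma_v=\chi(v)$ otherwise.
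\end{defn*}

We first make the labels almost independent by conditioning on a small amount of information. The idea of revealing a few variables in order to decorrelate the rest is due to Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}.

\begin{prop}\label{pin}
For each $J$ there is a partition of $\cE$ into events $\cF$ with the following properties. Given any $\cF$, the law of any $M$ or fewer labels in a common slice is within $\eta$ of the product of its marginals. Moreover
\[
\sum_{\cF}\Prb(\cF\mid\cE)\log\frac1{\Prb(\cF)}=O\Big(\frac{|Q|\log^2n}{n}\Big).
\]
\end{prop}

\begin{proof}
For any law of the labels, put $\Phi=\sum_AH(\sigma_A)-H(\sigma)\geq0$, where $H$ denotes entropy and $A$ runs over the parts. Let $\omega_A$ be the configuration inside $A$. Under $\Prb$ the $\omega_A$ are independent, so, writing $I$ for mutual information,
\[
H(\sigma)\geq I(\sigma;(\omega_A)_A)\geq\sum_AI(\sigma_A;\omega_A).
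\]
Hence $\Phi\leq\sum_AH(\sigma_A\mid\omega_A)$. Given $\omega_A$, the labels in $A$ are specified by one colour for each cluster of size at least $n$. Thus $\Phi\leq|Q|\log3/n$. Revealing whether $\cE$ occurs raises the mean of $\Phi$ by at most $\log2$, so $\Phi=O(|Q|/n)$ conditional on $\cE$.

Now repeat the following step. If, under the current conditional law, some set $W$ of at most $M$ vertices in a slice violates the first property, reveal $\sigma_W$. The vertices of $W$ lie in distinct parts, so the mean of $\Phi$ falls by at least $\sum_{v\in W}H(\sigma_v)-H(\sigma_W)$. By Pinsker's inequality this is at least $2\eta^2$. The expected number of steps is therefore $O(|Q|/(n\eta^2))$, and each step reveals entropy at most $M\log4$. Take the events $\cF$ to be the possible transcripts.
\end{proof}

We now perform the following experiment. Choose $J$ uniformly among sets of $\ell=\lceil n^{0.9}\rceil$ fibre directions, and choose a uniform slice $\Gamma$. Independently sample a configuration from $\Prb(\cdot\mid\cE)$. Let $\cF$ be the event of the partition which contains it, and put $\Prb'=\Prb(\cdot\mid\cF)$.

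Call a set of at most $M$ vertices of $Q$ \emph{distorted} if the laws of the edges inside it under $\Prb$ and $\Prb'$ are more than $\eta$ apart. Let $B_0$ be the union of $T\cap Q$ and a maximal family of disjoint distorted sets. No set disjoint from $B_0$ is distorted.

\begin{defn*}
An edge of $\Gamma$ is \emph{tight} if it avoids $B_0$ and the $\Prb'$-probability that it is open and has a star as an end is at most $\eta$. A vertex of $\Gamma\setminus B_0$ is \emph{good} if all but at most $\eta n$ of its edges in $\Gamma$ are tight.
\end{defn*}

\begin{prop}\label{good}
With probability $1-o(1)$, all but at most $n^{-0.7}|\Gamma|$ vertices of $\Gamma$ are good.
\end{prop}

\begin{proof}
Disjoint vertex sets carry independent configurations under $\Prb$, and the relative entropy of $\Prb'$ with respect to $\Prb$ is $\log(1/\Prb(\cF))$. By superadditivity and Pinsker's inequality, our family has at most $\log(1/\Prb(\cF))/(2\eta^2)$ members. Hence $\E|B_0|=O(n^{-0.9}|Q|)$.

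Next we count the open edges at stars, by an argument modelled on the sampling lemma of \cite{KKT}. Fix the configuration and a set $J'$ of $\ell+1$ fibre directions. Consider the open edges of $Q\setminus T$ which have a direction $j\in J'$ and an end that is a star with respect to $J'\setminus\{j\}$. Suppose that they contain a subgraph of minimum degree at least $1+\log_2n$. Take an edge of this subgraph, with direction $j$ and star end $v$, and delete all edges of direction $j$. The component of $v$ still has minimum degree at least $\log_2n$, and a subgraph of a hypercube with minimum degree $k$ has at least $2^k$ vertices. So $v$ is not a star, a contradiction. There are therefore at most $(1+\log_2n)|Q|$ such edges.

Averaging over $J$, the expected number of open edges with direction outside $J$ and a star as an end is $O(n^{0.1}|Q|\log n)$. This bound also absorbs the edges which meet $T$ or have a non-fibre direction. Summed over all slices, the expected number of edges that are not tight is thus $O(n^{0.1}|Q|\log^2n)$, and the expected number of vertices that are not good is $O(n^{-0.9}|Q|\log^3n)$. Markov's inequality completes the proof.
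\end{proof}

Fix $(J,\Gamma,\cF)$ for which the conclusion of Proposition~\ref{good} holds. The \emph{profile} of $v\in\Gamma$ is the vector $\pi_v=(\Prb'(\sigma_v=i))_{i=1,2,3}$. Write $\kappa(x,y)=\sum_{i\neq j}x_iy_j$. An edge outside $T$ is closed whenever its ends have different colours, so Proposition~\ref{pin} gives
\begin{align}
\kappa(\pi_u,\pi_v)&\leq q+o(1)&&\text{for every edge $uv$ of $\Gamma\setminus B_0$},\label{cross}\\
\pi_u\cdot\pi_v&\geq p-o(1)&&\text{for every tight edge $uv$}.\label{along}
\end{align}
If equality holds in (\ref{cross}) up to $o(1)$, then the edge is closed exactly when the labels are two different colours, apart from an event of probability $o(1)$. Similarly, near-equality in (\ref{along}) means that the edge is open exactly when the labels are the same colour, apart from such an event.

By (\ref{along}), each good vertex $v$ has a \emph{dominant colour} $c(v)$, of mass at least $p-o(1)$ in $\pi_v$. A \emph{wall edge} is an edge of $\Gamma$ whose ends are good and have different dominant colours. The next lemma plays the part of the optimisation problem in \cite{FP}.

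\begin{lem}\label{wall}
Each wall edge can be written as $uv$ so that, up to errors $o(1)$:
\begin{itemize}
\item $\pi_u$ has mass $\theta$ on $c(u)$ and mass $1-\theta$ on $c(v)$;
\item $\pi_v$ has mass $\beta$ on $c(v)$ and no other mass.
\end{itemize}
If $uu'$ and $vv'$ are tight edges in a common direction, other than that of $uv$, then $\pi_{u'}=\pi_u+o(1)$ and $\pi_{v'}=\pi_v+o(1)$.
\end{lem}

\begin{proof}
Such $u',v'$ exist because the ends are good. By compactness we may pass to a limit, in which $p=p_*$ and the errors vanish. Call the limiting profiles of $u,u',v,v'$ respectively $x,x',y,y'$, with $x_1,y_2\geq p_*$. Two profiles which have masses greater than $1/2$ on different colours have inner product less than $1/2$. So (\ref{along}) gives $x_1',y_2'\geq p_*$ as well.

Put $X_i=\sqrt{x_ix_i'}$ and $Y_i=\sqrt{y_iy_i'}$. These vectors have coordinate sum at most $1$ and Euclidean length at least $\beta$. By (\ref{cross}) and Cauchy--Schwarz, $\kappa(X,Y)\leq\theta\beta$.

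Consider the plane vectors $(X_1+X_3,X_2)$ and $(Y_2,Y_1+Y_3)$. Each has length at least $\beta$, coordinate sum at most $1$, and first coordinate greater than $1/2$. Its angle to the first axis therefore lies in $[0,\alpha]$, where $\alpha$ is the angle of $(\theta,1-\theta)$ and $\cos\alpha=\theta/\beta$. Their inner product is thus at least $\beta^2\cos\alpha=\theta\beta$, and it is at most $\kappa(X,Y)$. So both lengths equal $\beta$, and the angles are $0$ and $\alpha$ in some order. The first length being $\beta$ forces $X_3=0$, and by symmetry $Y_3=0$.

After exchanging the ends and the first two colours if necessary, we have $X=(\theta,1-\theta,0)$ and $Y=(0,\beta,0)$. Since $X$ has sum $1$, the AM--GM inequality gives $x=x'=X$. Finally $\kappa(x,y)=(1-\theta)y_1+\theta y_2+y_3\leq\theta\beta$, and likewise for $y'$. Together with $y_2y_2'=\beta^2$ this gives $y=y'=Y$.
\end{proof}

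We call $u$ the \emph{tail} of the wall edge and $v$ its \emph{head}. By their profiles, no vertex is both a head and a tail, and all the heads belonging to a given tail have the same dominant colour.

\begin{lem}\label{rule}
A head is adjacent to exactly one tail.
\end{lem}

\begin{proof}
Let $wv$ be a wall edge with head $v$, and suppose that another neighbour $u$ of $v$ is a tail. Choose $M_0$ directions, different from those of $uv$ and $wv$, in which Lemma~\ref{wall} applies both to $wv$ and to a wall edge at $u$. We may assume $M\geq3(M_0+1)$.

Consider the $M_0$ edges at $u$ in these directions. By Lemma~\ref{wall}, near-equality in (\ref{along}) and the law of large numbers, the proportion of them that are open is close to $\theta$ or to $1-\theta$, according to the label of $u$. The same holds at $w$. At $v$ the proportion is close to $\beta$ or to $0$. Thus each of the three labels can be read from these edges with error probability at most $\rho+o(1)$, where $\rho\to0$ as $M_0\to\infty$.

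The edges used at $w$ are vertex-disjoint from $uv$ and from those used at $u$ and $v$, and none of the vertices involved lies in $B_0$. By 1-independence, $\sigma_w$ is therefore independent of the triple $(\sigma_u,\sigma_v,\text{state of }uv)$ under $\Prb'$, up to an error $O(\rho)+o(1)$.

Suppose that $uv$ is open and $\sigma_v=*$. Apart from an event of probability $o(1)$, neither $u$ nor $w$ is a star, and $wv$ is open by near-equality in (\ref{cross}). Hence $\sigma_w=\sigma_u$. But $\sigma_w$ takes no value with probability more than $\theta+o(1)$. It follows that $\Prb'(uv\text{ open},\,\sigma_v=*)=O(\rho)+o(1)$, and so
\[
p\leq\pi_u\cdot\pi_v+O(\rho)+o(1)\leq\theta\beta+O(\rho)+o(1).
\]
Since $\theta\beta<1/2$, this is false when $M_0$ is a large constant.
\end{proof}

To pass from these local rules to the whole slice, we need a version of Talagrand's influence inequality \cite{Tal} which ignores a small set of vertices. We adapt the semigroup proof in \cite{CL}.

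\begin{lem}\label{iso}
Let $g:\{0,1\}^N\to\{0,1\}$ and let $B$ be a set of density $\gamma$. Let $\tau_i$ be the proportion of edges in direction $i$ which avoid $B$ and along which $g$ changes. If $\sum_i\tau_i\leq2$ and $\tau_i\leq\tau<1$ for all $i$, then
\[
\operatorname{Var}g\leq C\Big(\frac1{\log(1/\tau)}+\gamma\sqrt N\Big)
\]
for an absolute constant $C$.
\end{lem}

\begin{proof}
Let $D_ig(x)=(g(x)-g(x+e_i))/2$, let $P_t=\exp(-t\sum_iD_i)$, and put $V(t)=\sum_i\langle D_ig,P_tD_ig\rangle=\sum_i\|P_{t/2}D_ig\|_2^2$. The Fourier expansion gives $\int_0^1V(t)\,dt\geq(1-e^{-1})\operatorname{Var}g$.

Write $D_ig=G_i+G_i'$, where $G_i'$ is the contribution of the edges which meet $B$. The hypercontractive inequality $\|P_{t/2}G\|_2\leq\|G\|_{1+e^{-t}}$ (see \cite{OD}) gives $\|P_{t/2}G_i\|_2^2\leq\tau_i^{1+t/3}$ for $t\leq1$. Hence
\[
\sum_i\langle G_i,P_tD_ig\rangle\leq\tau^{t/3}+\tfrac12V(t).
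\]
Next, $P_tg(x)$ is the mean of $g$ at a noisy copy of $x$. Up to sign, $D_iP_tg(x)$ is $(e^{2t}-1)^{-1/2}$ times the covariance of this value of $g$ with the standardised $i$th noise variable. Bessel's inequality gives $\sum_i(D_iP_tg(x))^2\leq1/(2t)$ for every $x$, so
\[
\sum_i\langle G_i',P_tD_ig\rangle\leq\sum_i\langle1_B,|D_iP_tg|\rangle\leq\gamma\sqrt{N/(2t)}.
\]
Thus $V(t)\leq2\tau^{t/3}+2\gamma\sqrt{N/(2t)}$, and we integrate over $[0,1]$.
\end{proof}

Write $\Gamma_z=\Gamma\cap F_z$ for each fibre $F_z\subset Q$.

\begin{prop}\label{outer}
There are colours $c_\Gamma$ and $c_z$, determined by $(J,\Gamma,\cF)$, such that:
\begin{enumerate}
\item With $\Prb'$-probability $1-o(1)$, a proportion at least $p-o(1)$ of $\Gamma_z$ has colour $c_z$.
\item If $c_z\neq c_\Gamma$, then all but $o(|\Gamma|)$ vertices of $\Gamma_z$ have dominant colour $c_z$ and are tails of wall edges which leave $F_z$.
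\item If $c_z\neq c_\Gamma$, then all but $o(|\Gamma|)$ of the wall edges from $\Gamma_z$ to an adjacent $\Gamma_{z'}$ with tail in $\Gamma_z$ have a head of dominant colour $c_{z'}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{rule}, any subcube of $\Gamma$ contains at most as many wall edges as vertices. Let $I$ consist of the non-fibre directions, together with those in which a proportion more than $n^{-0.01}$ of the edges of $\Gamma$ are wall edges. Then $|I|=O(n^{0.01})$.

Let $\Gamma'$ be $\Gamma$ or one of the $\Gamma_z$. For a good vertex $v\in\Gamma'$, put $h(v)=c(v')$ if $v$ is the tail of a wall edge $vv'$ of $\Gamma'$ with direction in $I$. Otherwise put $h(v)=c(v)$. Define $h$ arbitrarily elsewhere. Let $B$ be the set of vertices which are not good, or have a neighbour that is not good in a direction of $I$. Its density is $O(n^{-0.69})$.

Let $vw$ be an edge of $\Gamma'\setminus B$. If it is a wall edge with direction in $I$, then $h(v)=h(w)$, since a head is not a tail. Suppose that it is not a wall edge. If neither end is a tail of the kind used to define $h$, then again $h(v)=h(w)$. Otherwise, say $vv'$ is such a wall edge with tail $v$, and complete the square with $w'$. The head $v'$ lies in only one wall edge, so $c(w')=c(v')\neq c(w)$, and $ww'$ is a wall edge. Its head cannot be $w$, which would then be adjacent to the two tails $v$ and $w'$. So $h(w)=c(w')=h(v)$.

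Outside $B$, therefore, $h$ changes only along wall edges with direction outside $I$. Applying Lemma~\ref{iso} to the indicator of each colour, with $\tau=4n^{-0.01}$, shows that $h$ takes a single value on all but $o(|\Gamma|)$ vertices. Call this value $c_\Gamma$ or $c_z$, as appropriate.

For part 1, consider the good vertices of $\Gamma_z$ with $h=c_z$. Those with $c(v)=c_z$ give mass at least $p-o(1)$ to $c_z$. Each of the others is a tail, and we pair it with one of its heads in $\Gamma_z$. These heads are distinct, and each pair gives total mass $1-\theta+\beta-o(1)>2p$ to $c_z$. The mean of $\pi_v(c_z)$ over $\Gamma_z$ is thus at least $p-o(1)$. The labels are almost pairwise independent, so Chebyshev's inequality gives part 1.

For part 2, the two versions of $h$ differ at almost every $v\in\Gamma_z$. They would agree if $v$ were the tail of a wall edge inside $\Gamma_z$ with direction in $I$. So $c(v)=c_z$, and $v$ is the tail of a wall edge leaving $F_z$. Part 3 holds because $h(v)=c(v)$ at every head.
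\end{proof}

\begin{defn*}
For an edge $f=zz'$ of $\Z^3$, let $\cE_f$ be the event that $K_z$ and $K_{z'}$ exist and lie in different clusters of $(F_z\cup F_{z'})\setminus T$. On this event, a column $x\in Q_n$ is \emph{split} if $(z,x)$ lies in the first of these clusters and $(z',x)$ in the second.

For a subcube $\Sigma$ of $Q_n$, let $\Delta_f(\Sigma)$ be the distance from $\nu$ of the law of the edges inside $\{z,z'\}\times\Sigma$, minimised over the two ways of naming the layers.
\end{defn*}

\begin{thm}\label{structure}
The following hold.
\begin{enumerate}
\item Each $K_z$ exists with probability $1-o(1)$.
\item For each block $Q$, with probability $1-o(1)$ its four clusters $K_z$ lie in at most two clusters of $Q\setminus T$.
\item If $\Prb(\cE_f)\geq\eps$, then the mean of $\Delta_f(\Sigma)$ over all $m$-dimensional subcubes $\Sigma$ is $o(1)$. So is the mean over $x\in Q_n$ of
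\[
\phi_f(x)=\Prb(\cE_f,\ x\text{ is closed but not split}).
\]
\end{enumerate}
\end{thm}

\begin{proof}
For a fixed $g:Q_n\to\{0,1\}$, the mean square difference between its average over a random slice and its overall average is $\E\sum_{\emptyset\neq S\subset J}\hat g(S)^2\leq\ell/n$. So by Proposition~\ref{outer}, with probability $1-o(1)$ in our experiment, $c_z$ is the colour of more than half of $F_z$ for every fibre in $Q$.

For part 1, suppose that the event $\cE$ that $K_z$ does not exist has probability at least $\eps$. Treat the vertices of $T$ as singleton clusters, and repeatedly merge the two smallest classes until at most three remain. This colours $F_z$ so that no colour covers more than half of it, a contradiction for large $n$. As $\eps$ is arbitrary, part 1 follows.

For part 2, let $\cE$ be the event that the four $K_z$ exist and lie in at least three clusters, and suppose that $\Prb(\cE)\geq\eps$. Colour so that all three colours occur among the $K_z$. Then, for a typical outcome of the experiment, there are $z,z'$ such that $c_z,c_{z'},c_\Gamma$ are distinct. By Proposition~\ref{outer} there is an $x$ for which $(z,x)$ and $(z',x)$ are tails of wall edges leaving their fibres, with different dominant colours. If $z,z'$ are adjacent, this gives a wall edge joining two tails. If they are diagonally opposite, a head is adjacent to both tails. Both are impossible.

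For part 3, take $\cE=\cE_f$. Give colours $1$ and $2$ to the clusters containing $K_z$ and $K_{z'}$, and colour $3$ to the rest. Typically $c_z=1$ and $c_{z'}=2$, and one of these differs from $c_\Gamma$. By Proposition~\ref{outer}, almost all rungs of $\Gamma$ are then wall edges with the same orientation, and with dominant colours $1$ in $F_z$ and $2$ in $F_{z'}$. Near-equality in (\ref{cross}) shows that such a column is closed but not split with $\Prb'$-probability $o(1)$. Averaging over the experiment gives the claim about $\phi_f$.

A uniform $m$-dimensional subcube $\Sigma$ uses no direction of $J$ with probability $1-o(1)$, so we may sample it inside $\Gamma$. With probability $1-o(1)$ all its rungs are wall edges as above, and all its edges in the two layers are tight. By Proposition~\ref{pin}, Lemma~\ref{wall} and near-equality in (\ref{cross}) and (\ref{along}), its law under $\Prb'$ is within $o(1)$ of $\nu$. It is not distorted, so the same is true under $\Prb$.
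\end{proof}

\section{Finding a leak in a wall}

The errors in Section~3 may be far larger than $p-p_*$, so we now need an argument with no additive error at all. We work on $Q_m\times\{0,1\}$ and write $C_x$ for the event that the column $x$ is closed. For $S\subset Q_m$, let $R_S$ be the event that there are closed columns $x,x'\notin S$ such that an open path joins $x^0$ to $x'^1$. This event is impossible under $\nu$.

\begin{thm}\label{leak}
For every $\eps>0$ there are $m$ and $\delta>0$ with the following property. Let $\Prb$ be a 1-independent measure on $Q_m\times\{0,1\}$, within distance $\delta$ of $\nu$, in which every edge is open with probability $p>p_*$. Then there are a set $S\subset Q_m$ and an event $\Lambda$, determined by the edges inside $S\times\{0,1\}$, such that
\[
\Prb(\Lambda)\geq\zeta\qquad\text{and}\qquad\Prb(R_S\mid\Lambda)>1-\eps.
\]
Here $\zeta>0$ depends only on $\eps$ and $p$.
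\end{thm}

\begin{proof}
For fixed $p$ the measures in question form a compact set, and the conditions $\Prb(\Lambda)>0$ and $\Prb(R_S\mid\Lambda)>1-\eps$ are open. So it is enough to find $\Lambda$ of positive probability. Suppose that there is none.

We choose a large integer $k$, then $r$, then $m$, and finally a small $\delta$. The letters $c$ and $C$ denote positive absolute constants, whereas constants implicit in $O(\cdot)$ may depend on $k,r,m,\eps$.

\medskip\noindent\emph{Probes.} A \emph{skeleton} is a tree with at most $2k$ vertices. We attach $2k$ new leaves to each of its vertices $y$: $k$ \emph{lower probes} and $k$ \emph{upper probes}. We embed the resulting tree in $Q_m$, using a different direction for each edge, and condition on all probes being closed columns. Put $a_y=1$ if $y^0$ has open edges to $x^0$ for at least two lower probes $x$, and $a_y=0$ otherwise. Define $b_y$ in the same way using $y^1$, the upper probes and layer $1$.

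The \emph{cell} of $y^0$ consists of $y^0$ and both vertices of each lower probe of $y$. The cell of $y^1$ is defined likewise from the upper probes. By 1-independence, for each fixed embedding:
\begin{itemize}
\item events determined inside disjoint unions of cells remain independent after the conditioning;
\item conditioning on a probe does not affect events which do not involve that probe.
\end{itemize}
Under $\nu$ we have $a_y=1$ exactly when $y^0$ is red, and $b_y=1$ exactly when $y^1$ is blue. Our conditional probabilities are within $O(\delta)$ of those for $\nu$.

We write $P$ and $E$ for conditional probability and expectation, averaged over a uniformly random embedding. The restriction of such an embedding to a subtree is again uniform. For a skeleton edge $yv$, define three \emph{losses} and three \emph{gains}:
\begin{align*}
D_1&=P(C_y,\ a_yb_y=0),&G_1&=P(C_y^c,\ a_y=b_y=1),\\
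D_2&=P(y^0v^0\text{ closed},\ a_y=a_v),&G_2&=P(y^0v^0\text{ open},\ a_y\neq a_v),\\
D_3&=P(y^1v^1\text{ closed},\ b_y=b_v=1),&G_3&=P(y^1v^1\text{ open},\ b_yb_v=0).
\end{align*}
Put $D=D_1+D_2+D_3$ and $G=G_1+G_2+G_3$. For any one embedding, a loss event has probability $O(\delta)$, and also $O(D)$ since there are only $O(1)$ embeddings. So two independent loss events occur together with probability $O(\delta D)$. We call quantities of this order \emph{negligible}. By the choice of $\delta$, each one that appears is at most $k^{-2}D$.

\medskip\noindent\emph{Step 1: the gains must exceed the losses.} Fix an embedding, and let $t_y$ and $u_y$ be the probabilities that $a_y=1$ and $b_y=1$. With losses and gains evaluated at this embedding, independence gives the exact identities
\begin{gather*}
t_yt_v+(1-t_y)(1-t_v)=p+D_2-G_2,\qquad u_yu_v=p+D_3-G_3,\\
t_yu_y=q-D_1+G_1,\qquad t_vu_v=q-D_1'+G_1',
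\end{gather*}
where $q=1-p$ and the primes refer to $v$. If $t,t'>1/2$ and $tt'+(1-t)(1-t')=s$, then $(2t-1)(2t'-1)=2s-1$, and AM--GM gives $tt'\geq\theta(s)^2$. Hence
\[
\theta(p+D_2-G_2)^2\,(p+D_3-G_3)\leq(q-D_1+G_1)(q-D_1'+G_1').
\]
By (\ref{id}) the two sides are equal when $p=p_*$ and there are no losses or gains. Near that point, the logarithms of all four factors have positive derivatives which are bounded away from $0$ and $\infty$. Applying the mean value theorem and averaging over embeddings, we obtain
\begin{equation}\label{balance}
(p-p_*)+D\leq CG.
\end{equation}
In the remaining steps we show that $G\leq Ck^{-1/5}D$. For large $k$ this contradicts (\ref{balance}), because $p>p_*$.

\medskip\noindent\emph{Step 2: breaches are negligible.} A \emph{breach} is an open path, over the skeleton, from a vertex $y^0$ with $a_y=1$ to a vertex $w^1$ with $b_w=1$. Fix an embedding and work for the moment without conditioning. Let $S$ consist of the skeleton and its probes, and let $\Lambda$ be the event that all probes are closed and there is a breach. By our supposition, $\Prb(\Lambda\setminus R_S)\geq\eps\Prb(\Lambda)$.

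Give each probe $r$ further neighbours, using new directions. If $r$ is large, then with probability at least $1-\eps/2$ every probe $x$ has a closed further neighbour $\bar x$. This event is independent of $\Lambda$. So with probability at least $\eps\Prb(\Lambda)/2$, both it and $\Lambda\setminus R_S$ occur.

In that case the breach is joined to two lower probes in layer $0$, and to two upper probes in layer $1$. Since $R_S$ fails, in one of the layers both of the corresponding edges $x\bar x$ are closed. The event that two adjacent columns are closed, and that a given edge between them is closed, has probability at most $\delta$. It also has probability $O(D)$, because once these two columns are equipped with probes it implies a loss event. We have found two such events on disjoint sets of vertices, and there are $O(1)$ choices for them. Thus $\Prb(\Lambda)=O(\delta D)$, and breaches are negligible under $P$. In particular $G_1$ is negligible.

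\medskip\noindent\emph{Step 3: two attachments.} If $y_1,y_2$ are skeleton neighbours of $v$, we claim that
\begin{equation}\label{two}
P(C_{y_1},\ C_{y_2},\ y_1^0v^0\text{ and }y_2^0v^0\text{ open},\ a_v=0)\leq Ck^{-2}D,
\end{equation}
and that the same holds in layer $1$ with $b_v$ in place of $a_v$.

Condition also on $C_{y_1}\cap C_{y_2}$. Then $y_1,y_2$ and the lower probes of $v$ are $k+2$ closed neighbours of $v$, which are exchangeable under the random embedding. Let $N$ be the number of them joined to $v$ by an open edge in layer $0$. The event in (\ref{two}) requires that $N\in\{2,3\}$ and that $y_1,y_2$ are among those counted. Its probability is thus at most $Ck^{-2}$ times that of $N\in\{2,3\}$.

Given $N\in\{2,3\}$, with probability at least $1/2$ neither $y_1$ nor $y_2$ is counted. Then $a_v=1$, while the column $y_1$ and the edge $y_1^0v^0$ are both closed. According to the value of $a_{y_1}$, this is a loss event of type 1 or 2. So $N\in\{2,3\}$ has probability at most $CD$, which proves (\ref{two}). The proof in layer $1$ is identical.

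\medskip\noindent\emph{Step 4: gains in layer $0$.} Take a skeleton in which $v$ has neighbours $y_1,\dots,y_k$ and $w$. Let $X$ be the proportion of $i$ for which $a_{y_i}=1$ and $y_i^0v^0$ is open. By symmetry, $G_2=2E[X;\,a_v=0]$.

The event $\{a_w=0,\ b_w=1,\ C_w^c\}$ has probability close to $(1-\theta)\beta$, and for each embedding it is independent of $\{X>0,\ a_v=0\}$. If both occur, then either there is a breach, or $v^0w^0$ is closed, which is a loss. Hence $P(X>0,\ a_v=0)\leq CD$.

The event that $y_1$ and $y_2$ are both counted by $X$ and that $a_v=0$ is independent of $\{b_{y_1}=b_{y_2}=1\}$, which has probability at least $c$. Together they imply a breach or the event in (\ref{two}). So the first event has probability at most $Ck^{-2}D$. Expanding the square, we get $E[X^2;\,a_v=0]\leq Ck^{-1}D$, and Cauchy--Schwarz gives $G_2\leq Ck^{-1/2}D$.

\medskip\noindent\emph{Step 5: gains in layer $1$.} For a skeleton vertex $y$ with a skeleton leaf $\hat y$ attached to it, let
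\[
W_y=\{y^0\hat y^0\text{ open},\ C_{\hat y}^c,\ b_{\hat y}=1\}.
\]
This event has probability close to $(1-\theta)^2\beta$, and does not involve the cell of $y^1$.

Let $v$ be another neighbour of $y$. The event $\{y^1v^1\text{ open},\ b_v=0\}$ is independent of $\{a_v=1\}\cap W_y$. Suppose that both occur and there is no breach. Then either $C_v$ holds, or else $v^0$ is joined to $y^1$, in which case $b_y=0$ and $C_y$ holds. By symmetry,
\begin{equation}\label{reduce}
G_3\leq C\,P(y^1v^1\text{ open},\ C_v,\ b_v=0)+O(\delta D).
\end{equation}

Now let $v$ have neighbours $y_1,\dots,y_5$, each with a leaf $\hat y_i$. Let $A$ be the event that all five edges $y_i^1v^1$ are open and $b_v=0$. Either two of the $b_{y_i}$ equal $1$, or four equal $0$.

In the first case, say $b_{y_1}=b_{y_2}=1$, we intersect with the independent event $\{a_{y_1}=a_{y_2}=1\}$. Unless there is a breach, $y_1$ and $y_2$ are then closed. By Step~3 this case has probability at most $Ck^{-2}D$.

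In the second case, say $b_{y_1}=\dots=b_{y_4}=0$, we intersect with the independent event $\{a_{y_1}=a_{y_2}=1\}\cap W_{y_3}\cap W_{y_4}$, which has probability at least $c$. If one of the rungs at $y_1,y_2$ and one of the rungs at $y_3,y_4$ are open, there is a breach through $v^1$. Otherwise we have two independent loss events of type 1. This case is therefore negligible, and $P(A)\leq Ck^{-2}D$.

Finally let $v$ have neighbours $y_1,\dots,y_k$, and let $Y$ be the proportion of $i$ for which $y_i^1v^1$ is open. Put $A'=\{C_v,\ b_v=0\}$, so that $P(A')\leq D$. Then
\[
E[Y^5;A']\leq\frac{10}kP(A')+P(A)\leq Ck^{-1}D,
\]
and H\"older's inequality gives $E[Y;A']\leq Ck^{-1/5}D$. The left side is the probability in (\ref{reduce}). Hence $G_3\leq Ck^{-1/5}D$, which completes the proof.
\end{proof}

\section{Results}

We now fix $\eps=10^{-60}$ and take $m$ and $\delta$ from Theorem~\ref{leak}. Let $n$ be large, independently of $p$, and let $\Prb$ be as in Section~3, with $p_*<p\leq p_*+1/n$. The \emph{base configuration} consists of the states of the edges which avoid $T$.

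\begin{prop}\label{gadget}
We can choose $T$, and for each edge $f=zz'$ of $\Z^3$ a set $\Sigma_f\subset Q_n$ and an event $\Lambda_f$, so that:
\begin{enumerate}
\item The sets $V_f=\{z,z'\}\times\Sigma_f$ are pairwise disjoint subsets of $T$.
\item $\Lambda_f$ is determined by the edges inside $V_f$, and $\Prb(\Lambda_f)\geq\zeta$.
\item $\Prb(L_f\mid\Lambda_f)\geq1-2\eps$, where $L_f$ is the event that $K_z$ and $K_{z'}$ exist and lie in the same cluster of $((F_z\cup F_{z'})\setminus T)\cup V_f$.
\end{enumerate}
\end{prop}

\begin{proof}
For an $m$-dimensional subcube $\Sigma$, put
\[
\Delta_f^+(\Sigma)=\Delta_f(\Sigma)+\frac1n\sum_{x\in\Sigma}\sum_{u\sim x}\Delta_f(\{x,u\}).
\]
Let $\cT_f$ be a list of $\lceil2^n/n\rceil$ independent uniform $m$-dimensional subcubes. Let $N_f(u)$ count the pairs $(\Sigma,x)$ with $\Sigma\in\cT_f$, $x\in\Sigma$ and $x\sim u$. This is a sum of independent terms, each at most $m$, with total mean $O(1)$. By Markov's inequality we can therefore fix $\cT_f$ so that $\sum_uN_f(u)^2=O(2^n)$, and so that the mean of $\Delta_f^+$ over $\cT_f$ is at most three times its mean over all subcubes. Let $T$ be the union of the sets $\{z,z'\}\times\Sigma$ over all $f=zz'$ and $\Sigma\in\cT_f$. Its density in each fibre is $O(1/n)$, so Theorem~\ref{structure} applies.

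We treat the edges $f$ one at a time. If $\Prb(\cE_f)<\eps$, take $\Sigma_f=\emptyset$ and let $\Lambda_f$ be the sure event. Part 1 of Theorem~\ref{structure} then gives what we need.

Otherwise we apply part 3 of that theorem, with $m$ and also with $1$ in place of $m$. The mean of $\Delta^+_f$ over $\cT_f$ is $o(1)$. By Cauchy--Schwarz,
\[
\sum_{\Sigma\in\cT_f}\frac1n\sum_{x\in\Sigma}\sum_{u\sim x}\phi_f(u)=\frac1n\sum_uN_f(u)\phi_f(u)=o(|\cT_f|).
\]
Each point lies in $O(2^{n/2})$ members of $\cT_f$, and only ten other edges meet $f$. So we can choose $\Sigma_f\in\cT_f$, disjoint from the subcubes already chosen for those edges, such that
\begin{equation}\label{typ}
\Delta_f^+(\Sigma_f)+\frac1n\sum_{x\in\Sigma_f}\sum_{u\sim x}\phi_f(u)=o(1).
\end{equation}
In particular $\Delta_f(\Sigma_f)\leq\delta$, and Theorem~\ref{leak} supplies $S\subset\Sigma_f$ and $\Lambda_f$.

Call $x\in\Sigma_f$ \emph{anchored} if it is joined, by open edges in both layers, to a neighbouring column which is split. Under $\nu$, two adjacent closed columns are always joined in both layers. Testing $j$ distinct random neighbours of $x$ therefore gives
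\[
\Prb(\cE_f,\ x\text{ closed and not anchored})\leq p^j+\frac jn\sum_{u\sim x}\big(\phi_f(u)+\Delta_f(\{x,u\})\big).
\]
By (\ref{typ}) this is $o(1)$ if $j\to\infty$ slowly enough.

Let $Z$ be the event that $K_z$ or $K_{z'}$ does not exist, or that $\cE_f$ holds and some closed column of $\Sigma_f\setminus S$ is not anchored. Then $\Prb(Z)=o(1)$. The event $Z$ involves no edge meeting $\{z,z'\}\times S$, so it is independent of $\Lambda_f$. If $R_S$ occurs inside $V_f$ and $Z$ does not occur, then $L_f$ holds. This proves part 3.
\end{proof}

The events $\Lambda_f$ may be extremely unlikely. We next separate them from the rest of the randomness.

For a finite set $A$ of edges of $\Z^3$, consider the law of the base configuration and of $(1_{L_f})_{f\in A}$, conditional on $\bigcap_{f\in A}\Lambda_f$. Each $\Lambda_g$ is independent of the base configuration and all $(L_f,\Lambda_f)$ with $f\neq g$, taken together, because these involve no vertex of $V_g$. The conditional laws are therefore consistent, and define a law $\widehat\Prb$ for the base configuration and all the $1_{L_f}$. Under $\widehat\Prb$, let $(\xi_f)$ be further independent Bernoulli variables with means $\Prb(\Lambda_f)$.

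\begin{prop}\label{sprinkle}
The joint law of the base configuration and $(1_{\Lambda_f\cap L_f})_f$ under $\Prb$ equals the joint law of the base configuration and $(\xi_f1_{L_f})_f$ under $\widehat\Prb$.
\end{prop}

\begin{proof}
For every event $B$ of the base configuration and every finite $A$,
\[
\Prb\Big(B\cap\bigcap_{f\in A}(\Lambda_f\cap L_f)\Big)=\widehat\Prb\Big(B\cap\bigcap_{f\in A}L_f\Big)\prod_{f\in A}\Prb(\Lambda_f).
\]
These probabilities determine the two laws.
\end{proof}

From now on we work under $\widehat\Prb$. We use the dual cubic lattice, in which an edge of $\Z^3$ corresponds to a plaquette, and a unit square (that is, a block) corresponds to a dual edge.

\begin{defn*}
A block $Q$ is \emph{faulty} if $L_f$ fails for one of its four edges, or if its clusters $K_z$ lie in at least three clusters of $Q\setminus T$. A dual edge is faulty if its block is.
\end{defn*}

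Neighbouring blocks overlap, so they need not be faulty independently. As in \cite{Ball}, we pass to independent blocks and count paths.

\begin{prop}\label{paths}
The probability that a given dual vertex starts a self-avoiding path of $k$ faulty dual edges is at most $2^{-k}$.
\end{prop}

\begin{proof}
By Theorem~\ref{structure} and Proposition~\ref{gadget}, a block is faulty with probability at most $9\eps$. To compute the probability that several disjoint blocks are all faulty, we need only condition on the $\Lambda_f$ for their own edges. Each of these events is determined inside its block, so disjoint blocks are faulty independently under $\widehat\Prb$.

A block meets at most $48$ blocks, including itself, so any $k$ blocks include at least $k/48$ disjoint ones. There are at most $6^k$ paths, and $6(9\eps)^{1/48}\leq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\Z^3\times Q_n$ is a subgraph of $\Z^d$ for $d\geq n+3$, Lemma~\ref{lower} gives both lower bounds, and it is enough to prove that $\pmax(\Z^3\times Q_n)\leq p_*$. Deleting edges independently preserves 1-independence. So we may assume that every edge is open with probability exactly $p\in(p_*,p_*+1/n]$, as above.

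Put $z,z'\in\Z^3$ in the same \emph{class} if $K_z$ and $K_{z'}$ exist and are connected in the base configuration. A site without a $K_z$ forms a class by itself. Let $U$ be the smallest union of classes which contains $[-R,R]^3\cap\Z^3$ and has no boundary edge $f$ with $\xi_f1_{L_f}=1$. By Proposition~\ref{sprinkle}, the probability under $\Prb$ of an infinite open cluster is at least the probability that $U$ is infinite. We show that this tends to $1$ as $R\to\infty$.

All distances below are in $\ell^\infty$. For an edge $f$ joining two different classes, let $\Pi(f)$ be the set of edges $g$ which join the same two classes and for which $L_g$ holds. Consider the following two events.
\begin{enumerate}
\item No dual vertex at a distance $\rho\geq R/2$ from the origin starts a self-avoiding faulty path of length at least $\rho/20$.
\item For each such edge $f$ at a distance $\rho\geq R$ from the origin with $|\Pi(f)|\geq\rho/20$, some $g\in\Pi(f)$ has $\xi_g=1$.
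\end{enumerate}
The first has probability tending to $1$ by Proposition~\ref{paths}. The $\xi_g$ are independent of the sets $\Pi(f)$, so the second fails with probability $O\big(\sum_{\rho\geq R}\rho^2(1-\zeta)^{\rho/20}\big)$, which tends to $0$. Suppose that both events hold, that $R$ is large, and that $U$ is finite. We derive a contradiction by a homological form of Lebesgue's covering argument.

For a finite $W\subset\Z^3$, let $\partial W$ be the set of plaquettes dual to its boundary edges. We regard sets of plaquettes as chains mod $2$. Join two plaquettes of $\partial U$ if they share a dual edge that is not faulty, and call the components $\Pi_1,\dots,\Pi_s$ \emph{pieces}.

A block which is not faulty meets at most two classes, and $L_g$ holds on all of its edges. So a piece with more than one plaquette is contained in $\Pi(f)$ for each of its members $f$. Since $\Pi(f)$ consists of boundary edges of $U$, the second event shows that a piece containing a plaquette at distance $\rho$ from the origin has at most $\rho/20$ plaquettes.

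Every dual edge lies in an even number of plaquettes of $\partial U$. If it is not faulty, these all belong to one piece. The boundary of $\Pi_j$ is therefore a 1-cycle of faulty dual edges, and its restriction $b_{j,Y}$ to any connected component $Y$ of faulty dual edges is again a cycle. Moreover $\sum_jb_{j,Y}=0$. By the first event, each $Y$ that meets a piece is finite. For each such $Y$, choose a linear map $\Psi_Y$ which sends every cycle in $Y$ to a 2-chain with that boundary, lying in the smallest box containing $Y$. This is possible because a box is contractible. Put
\[
\Pi_j'=\Pi_j+\sum_Y\Psi_Y(b_{j,Y}).
\]
Each $\Pi_j'$ is a finite 2-cycle, so $\Pi_j'=\partial W_j$ for a finite set $W_j$, which lies in any box containing $\Pi'_j$. By linearity $\sum_j\Pi_j'=\partial U$, so $U$ is the symmetric difference of the $W_j$. In particular some $W_j$ contains the origin.

Take a plaquette of this $\Pi_j$, at distance $\rho\geq R$ from the origin. By the bound on the size of pieces and the first event, all of $\Pi_j'$ lies within distance $\rho/5$ of this plaquette. The same is then true of $W_j$, which therefore cannot contain the origin. This contradiction shows that $U$ is infinite, and so an infinite open cluster exists almost surely.
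\end{proof}

\section{Lower Dimensions}

Since $\pmax(\Z^d)$ is non-increasing in $d$, Theorem~\ref{main} shows that there is a least dimension $d_0$ from which $\pmax(\Z^d)=4-2\sqrt3$. The planar lower bound of \cite{BJSS} gives $d_0\geq3$. We have not extracted an explicit upper bound, and our argument would give a very large one, since Theorem~\ref{leak} needs vertices of high degree and Lemma~\ref{iso} gains only a logarithm.

Three unbounded directions were needed in the last step of the proof. There the boundary of a piece is a union of closed curves, and each can be filled in near the cluster of faulty edges that carries it. In the plane the boundary of a piece consists of points, which may be far apart, and the argument fails. We do not know whether $\pmax(\Z^2\times Q_n)=4-2\sqrt3$ for some finite $n$, nor whether $d_0=3$.

\begin{thebibliography}{99}

\bibitem{BB} P.~Balister and B.~Bollob\'as, Critical probabilities of 1-independent percolation models, \emph{Combin. Probab. Comput.} 21 (2012), 11--22.

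\bibitem{BBW} P.~Balister, B.~Bollob\'as and M.~Walters, Continuum percolation with steps in the square or the disc, \emph{Random Structures Algorithms} 26 (2005), 392--403.

\bibitem{BJSS} P.~Balister, T.~Johnston, M.~Savery and A.~Scott, Improved bounds for 1-independent percolation on $\Z^n$, arXiv:2206.12335.

\bibitem{Ball} N.~Ball, Rigorous confidence intervals on critical thresholds in 3 dimensions, \emph{J. Stat. Phys.} 156 (2014), 574--585.

\bibitem{CL} D.~Cordero-Erausquin and M.~Ledoux, Hypercontractive measures, Talagrand's inequality, and influences, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer (2012), 169--189.

\bibitem{DFH} A.~N.~Day, V.~Falgas-Ravry and R.~Hancock, Long paths and connectivity in 1-independent random graphs, \emph{Random Structures Algorithms} 57 (2020), 1007--1049.

\bibitem{FP} V.~Falgas-Ravry and V.~Pfenninger, 1-independent percolation on $\Z^2\times K_n$, \emph{Random Structures Algorithms} 62 (2023), 887--910.

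\bibitem{KKT} D.~R.~Karger, P.~N.~Klein and R.~E.~Tarjan, A randomized linear-time algorithm to find minimum spanning trees, \emph{J. ACM} 42 (1995), 321--328.

\bibitem{Mon} A.~Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008), 385--403.

\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press (2014).

\bibitem{RT} P.~Raghavendra and N.~Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, in \emph{Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms} (2012), 373--387.

\bibitem{Tal} M.~Talagrand, On Russo's approximate zero-one law, \emph{Ann. Probab.} 22 (1994), 1576--1587.

\end{thebibliography}

\end{document}
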